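\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\Om}{\Omega}
\newcommand{\BOm}{\overline\Omega}
\newcommand{\lB}{\bar B}
\newcommand{\lmu}{\bar\mu}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\diff}{\mathrm{Diff}_\mu}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
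\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Obstructions to relaxation with current sheets]{Generic obstructions to magnetic relaxation\\ with current sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the picture of ideal relaxation due to Parker and Moffatt, a frozen-in magnetic field tends to a magnetohydrostatic equilibrium that is regular away from current sheets, where its topology may degenerate. We prove that, in any toroidal domain, a thin set of sheets does not suffice for a generic braided field with a magnetic axis. No sequence of braided ideal deformations of such a field with bounded energy converges, locally uniformly off the singular set, to a bounded braided equilibrium whose singularities are tangential, of power type, and confined to a set of box dimension less than three. The limit is not assumed to be topologically equivalent to the initial field, the deformations may be compressible, and the wall may move. The core of the proof is a rigidity theorem showing that certain chaotic islands of area-preserving maps survive in limits of conjugates, although the conjugacies satisfy no a priori estimate.
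\end{abstract}

\maketitle

\section{Introduction}

Magnetic relaxation was put forward by Arnold~\cite{Arnold} and Moffatt~\cite{Moffatt} as a way of producing solutions to the magnetohydrostatic (MHS) equations
\begin{equation}\label{E.MHS}
\lB\times\curl\lB+\nabla P=0\,,\qquad \Div\lB=0\,,
\end{equation}
which are also the equations of steady Euler flows. A viscous, perfectly conducting plasma loses energy while its magnetic lines are carried by the fluid, so it should settle into an equilibrium that retains some memory of the initial field. Parker~\cite{Parker} argued that for most topologies this equilibrium cannot be smooth, and that the field develops tangential discontinuities, or current sheets. Accordingly, Moffatt only required the final state to be \emph{topologically accessible}, that is, a limit of deformations of the initial field which may degenerate as time goes to infinity.

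Enciso and Peralta-Salas~\cite{EP} obtained a rigorous generic obstruction. In an analytic axisymmetric toroidal domain, they found a locally generic set of braided fields that no volume-preserving diffeomorphism maps to a smooth equilibrium. As they point out, a long-time limit need not be the image of the initial field under a diffeomorphism. Their theorem therefore leaves open the two phenomena that the physical picture predicts: the limit may have a different topology, and it may carry current sheets. Both are familiar in the plane, where an X-point collapses to a sheet~\cite{Syrovatskii}, and three-dimensional equilibria with finitely many sheets are known to exist~\cite{BL,ELP}.

The question is then whether current sheets are enough to accommodate a generic field. Moffatt noticed that chaotic fields fit poorly into this picture~\cite{Moffatt,Moffatt21}, and Gruzinov~\cite{Gruzinov} proposed on heuristic grounds that the singular layers of a generic relaxed state fill a volume. In this paper we prove that a thin set of sheets is generically not enough, even when the topology is allowed to change in the limit.

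\subsection{Ideal relaxation and current sheets}

Let $\DD$ be the closed unit disk. A \emph{toroidal domain} $\Om$ is the interior of the image of a smooth embedding $Y:\DD\times(\RR/2\pi\ZZ)\to\RR^3$. We regard the chart~$Y$ as part of the data. It provides an angle $\theta$ on~$\BOm$ and identifies the section $\{\theta=0\}$ with~$\DD$. With $B^\theta:=B\cdot\nabla\theta$, the space of \emph{braided fields} is
\[
\cB(\BOm):=\{B\in C^\infty(\BOm,\RR^3):\Div B=0,\ B\text{ is tangent to }\partial\Om,\ B^\theta>0\}\,,
\]
with the $C^\infty$ topology. Each braided field has a Poincar\'e map $\Pi_B:\DD\to\DD$. We say that $B$ has a \emph{magnetic axis} if $\Pi_B$ has an elliptic periodic point, of any period. These fields form an open set $\cE(\BOm)\subset\cB(\BOm)$.

By Alfv\'en's theorem, any ideal evolution, compressible or not, transforms $B_0$ into fields of the form
\[
X_\#B_0:=\Big(\frac{DX\,B_0}{|\det DX|}\Big)\circ X^{-1}\,,
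\]
where $X$ is a diffeomorphism. If $X$ preserves the volume, this is the usual push-forward. The limits we consider are the following.

\begin{definition}\label{D.tame}
A \emph{tame equilibrium} on a toroidal domain $\Om'$ consists of a closed set $S$, with $\partial\Om'\subset S\subset\overline{\Om'}$, and a $C^1$ solution $(\lB,P)$ of~\eqref{E.MHS} on $O:=\Om'\setminus S$ whose flow $\phi^t$ is complete on~$O$. Writing $d:=\min\{1,\dist(\cdot,S)\}$, we require that for some integer $m\geq2$:
\begin{enumerate}
\item[(T1)] $\vol\{x\in\overline{\Om'}:d(x)<r\}\leq m\,r^{1/m}$ for $0<r\leq1$.
\item[(T2)] $|\lB|\leq m$ and $\lB^\theta\geq1/m$ on $O$.
\item[(T3)] For $x\in O$ and $|t|\leq1$ one has $d(\phi^tx)\geq d(x)^m/m$, and the $C^{1,1/m}$ norms of $\lB$ and $\phi^t$ on the open ball of center $x$ and radius $d(x)/2$ are at most $m\,d(x)^{-m}$.
\end{enumerate}
A field $B_0\in\cB(\BOm)$ \emph{relaxes} to this equilibrium if there are diffeomorphisms $X_n:\BOm\to\overline{\Om'}$ such that the fields $(X_n)_\#B_0$ are braided, are bounded in $L^2$, and converge to $\lB$ uniformly on compact subsets of~$O$.
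\end{definition}

Completeness of the flow says that the singularities are tangential. Condition~(T1) says that $S$ has upper box dimension less than three, and (T3) that the singularities obey some power law. Braided equilibria of class $C^{1,\beta}(\overline{\Om'})$ tangent to the boundary are tame, with $S=\partial\Om'$. So are piecewise smooth braided equilibria with finitely many toroidal sheets, of the type constructed in~\cite{BL,ELP}. The definition also allows infinitely many sheets, filaments and fractal singular sets, and it imposes no jump conditions on~$S$. As for the notion of convergence, note that a subsequence converges locally uniformly in any open set where the currents are locally bounded in $L^p$ with $p>3$.

\subsection{Obstructions to relaxation}

Our main result is the following.

\begin{theorem}\label{T.main}
Let $\Om$ be any toroidal domain. There is a residual subset of $\cE(\BOm)$ whose elements do not relax to any tame equilibrium, on any toroidal domain.
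\end{theorem}

Thus, suppose that a generic field converges in the above sense to a bounded braided equilibrium with tangential singularities. Then either the singular set has full box dimension, or the singularities are worse than any power law. Already when $S=\partial\Om$, the theorem replaces the orbit of $B_0$ under the diffeomorphism group by its closure in the uniform norm. This is what makes it applicable to evolution equations.

\begin{corollary}\label{C.dyn}
Let $B_0$ be in the residual set of Theorem~\ref{T.main}. Let $B(t)$ be a global smooth solution in~$\Om$, with $B(0)=B_0$, of the viscous non-resistive MHD equations or of Moffatt's relaxation equations (see Appendix~\ref{A.dyn}). Then either $\inf_{t,x}B^\theta(t,x)\leq0$, or
\[
\limsup_{t\to\infty}\|\curl B(t)\|_{C^\beta(\BOm)}=\infty\qquad\text{for every }\beta\in(0,1)\,.
\]
\end{corollary}

\begin{remark}
If $X_\#B_0$ is a smooth equilibrium, it is tame for the chart $X\circ Y$, and $B_0$ relaxes to it along a constant sequence. Moreover, maps with elliptic periodic points are dense in the Newhouse domain~\cite{Duarte}. Hence Theorem~\ref{T.main} contains the generic nonexistence statement of~\cite{EP}, with no symmetry or analyticity assumption on the domain. If the Newhouse domain is dense, as has been conjectured, our residual set is residual in all of $\cB(\BOm)$. We do not prove this conjecture.
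\end{remark}

\begin{remark}
One cannot expect to drop all regularity assumptions on the limit, since convex integration yields H\"older continuous weak equilibria with prescribed topology on the three-torus~\cite{EPP}. The theorem does not cover sequences that converge only in~$L^2$, or that cease to be braided.
\end{remark}

We take from~\cite{EP} the strategy of studying genericity through Poincar\'e maps, and of playing smooth dynamics against the analyticity of equilibria without first integrals. The new difficulty is that the maps $X_n$ satisfy no estimate, so the dynamics of the limit is a priori unrelated to that of~$B_0$. We show that the chaotic islands of Berger and Turaev~\cite{BT} create compactness: after composition with a suitable power of the dynamics, the conjugacies become equicontinuous over the island. The limit is then a transitive, hence analytic, equilibrium on an open invariant set. This is incompatible with the fluxes enclosed by the homoclinic tangles of the island, which we can perturb one at a time.

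In Section~\ref{S.outline} we prove Theorem~\ref{T.main} assuming several auxiliary results. Section~\ref{S.tame} deals with the Poincar\'e maps of tame equilibria, and Section~\ref{S.rigidity} contains the rigidity theorem. In Section~\ref{S.homoclinic} we find a homoclinic orbit of the limit away from the singular set, and in Section~\ref{S.areas} we study the areas that homoclinic orbits enclose. The corollary is proved in the appendix.

\section{Proof of the main theorem}\label{S.outline}

The Poincar\'e map of a braided field preserves the magnetic flux through~$\DD$. We always normalize the flux to be a probability measure. Given such a smooth measure~$\mu$, we write $\diff$ for the space of $C^\infty$ diffeomorphisms of~$\DD$ that preserve $\mu$ and the orientation. Likewise, a tame equilibrium has a Poincar\'e map $F:D\to D$, where $D:=\DD\setminus S$, and an invariant normalized flux measure $\lmu$ on~$D$.

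\subsection{Reduction to limits of conjugate maps}

Let $\cZ_m$ be the set of fields in $\cE(\BOm)$ that relax to an equilibrium satisfying (T1)--(T3) with constant~$m$, on a domain whose chart $Y$ satisfies $\|Y\|_{C^3}\leq m$ and $\mathrm{Lip}(Y^{-1})\leq m$. It suffices to show that each $\cZ_m$ is nowhere dense. The following proposition, proved in Section~\ref{S.tame}, applies to the fields in its closure.

\begin{proposition}\label{P.reduction}
Let $B_*\in\cB(\BOm)$ be in the closure of $\cZ_m$, with Poincar\'e map $G$ and flux measure~$\mu$. Then there are a tame equilibrium, on a toroidal domain with a $C^2$ chart, maps $G_n\in\diff$ and diffeomorphisms $h_n$ of $\DD$ such that, setting $F_n:=h_n^{-1}\circ G_n\circ h_n$,
\begin{equation}\label{E.conv}
\begin{gathered}
G_n\to G\ \text{ in }C^\infty\,,\qquad F_n^{\pm1}\to F^{\pm1}\ \text{ locally uniformly on }D\,,\\
h_n^*\mu\to\lmu\ \text{ in total variation}\,.
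\end{gathered}
\end{equation}
Here $F$, $D$ and $\lmu$ are those of the tame equilibrium.
\end{proposition}

\subsection{Anosov islands survive in the limit}

Let $A:=\left(\begin{smallmatrix}13&8\\8&5\end{smallmatrix}\right)$ act on $\TT^2=\RR^2/\ZZ^2$, and let $Z$ be the set of the four points with $2x=0$. We fix a small absolute constant $\ep_0>0$. An open set $U$ in the interior of $\DD$ is an \emph{Anosov island} of $G\in\diff$, of period~$q$, if:
\begin{enumerate}
\item The sets $U,G(U),\dots,G^{q-1}(U)$ are pairwise disjoint and $G^q(U)=U$.
\item There is a diffeomorphism $(\TT^2\setminus Z)/\{\pm1\}\to U$ under which $g:=G^q$ is induced by an odd homeomorphism $\hat g$ of $\TT^2$ that fixes each point of~$Z$, is smooth off~$Z$, and satisfies $\sup\|D\hat g-A\|<\ep_0$.
\end{enumerate}

\begin{theorem}[Berger--Turaev~\cite{BT}]\label{T.BT}
Every $G\in\diff$ with an elliptic periodic point is a $C^\infty$ limit of maps in $\diff$ that have an Anosov island.
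\end{theorem}

The main theorem of~\cite{BT} is phrased in terms of metric entropy, and it is proved by constructing such an island. The description as a small Lipschitz perturbation of~$A$ is obtained in the proof of~\cite[Proposition~2.1]{BT}; see also the account in~\cite[Sections~3.2 and~4.2]{Arnaud}.

Arbitrarily small perturbations destroy an Anosov island, so the maps $G_n$ in~\eqref{E.conv} need not have one. Nevertheless, the island reappears in the limit. This is the key result of the paper, and we prove it in Section~\ref{S.rigidity}.

\begin{theorem}\label{T.rigidity}
Let $G\in\diff$ have an Anosov island $U$ of period~$q$. Let $F$ be a homeomorphism of an open subset $D$ of the interior of~$\DD$, and let $\lmu$ be a probability measure on $D$ with continuous positive density. Assume~\eqref{E.conv}, and set $g:=G^q$, $f:=F^q$. Then, after passing to a subsequence and replacing $h_n$ by $G_n^{qt_n}\circ h_n$ for suitable integers~$t_n$, there is a nonempty open set $W=f(W)\subset D$ such that:
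\begin{enumerate}
\item $h_n$ converges locally uniformly on $W$ to a map $h:W\to U$, and $h\circ f=g\circ h$.
\item $\mu(h(V))\geq\lmu(V)$ for every compact set $V\subset W$.
\item $f$ is topologically transitive on $W$.
\end{enumerate}
\end{theorem}

This replacement of $h_n$ changes neither $F_n$ nor $h_n^*\mu$. The map $h$ resembles the semiconjugacies given by global shadowing~\cite{Handel}, but we cannot use isotopy classes because nothing is known about $F_n$ near~$S$. For other invariants of uniform limits of conjugates, see~\cite{LSV}.

\subsection{Homoclinic areas and conclusion of the proof}\label{SS.areas}

Let $\psi$ be an area-preserving $C^1$ diffeomorphism of a surface. A \emph{homoclinic pair} $(p,z)$ of $\psi$ consists of a hyperbolic fixed point $p$ with positive eigenvalues and a transverse homoclinic point $z$ of~$p$. Take a small neighborhood $\cN$ of $p$, and an integer $i$ so large that $\psi^iz$ and $\psi^{-i}z$ lie on the local stable and unstable manifolds in~$\cN$. Take short arcs $J^u\subset W^u(p)$ through $\psi^iz$ and $J^s\subset W^s(p)$ through $\psi^{-i}z$. By the $\lambda$-lemma, for each large $k$ there is exactly one point $c_k$ such that
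\begin{equation}\label{E.ck}
\psi^{i-k}c_k\in J^u\,,\qquad \psi^{k-i}c_k\in J^s\,,\qquad \psi^tc_k\in\cN\ \text{ for }|t|\leq k-i\,.
\end{equation}
As $k\to\infty$, the orbit of $c_k$ tends to the closure of the orbit of~$z$ in the Hausdorff distance. The points $p,\psi^kz,c_k,\psi^{-k}z$ are the corners of a curvilinear rectangle $R_k$, with sides on $W^s(p)$ and $W^u(p)$, which shrinks to~$p$. For large~$k$, this rectangle is independent of the auxiliary choices.

We call the areas $a_k$ of the rectangles $R_k$ the \emph{area sequence} of the pair. We say that a sequence is \emph{analytic} if
\[
a_k=\Phi(\lambda^k,k\lambda^k)\qquad\text{for all large }k\,,
\]
where $\lambda\in(0,1)$ and $\Phi$ is holomorphic near the origin of~$\mathbb C^2$. The next two propositions are proved in Section~\ref{S.areas}.

\begin{proposition}\label{P.analytic}
Suppose that $\psi$ and the area form are analytic near $p$, and that the arcs $J^u,J^s$ are analytic. Then the area sequence of $(p,z)$ is analytic.
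\end{proposition}

\begin{proposition}\label{P.dense}
Let $G\in\diff$ have an Anosov island $U$ of period~$q$. Arbitrarily close to $G$ there is a map $G'\in\diff$, for which $U$ is still an Anosov island, such that no homoclinic pair in $U$ of a positive power of $(G')^q$ has an analytic area sequence.
\end{proposition}

The last ingredient, proved in Section~\ref{S.homoclinic}, transfers an area sequence from the limit to the island.

\begin{proposition}\label{P.homoclinic}
In Theorem~\ref{T.rigidity}, suppose that $F$, $D$ and $\lmu$ come from a tame equilibrium. Then for some $N\geq1$ there are homoclinic pairs $(\bar p,\bar z)$ of $f^N$ in $W$ and $(p,z)$ of $g^N$ in $U$ whose area sequences, for $\lmu$ and $\mu$ respectively, agree for all large~$k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Let $B\in\cE(\BOm)$, with flux measure~$\mu$. Every map in $\diff$ close enough to $\Pi_B$ is the Poincar\'e map of a braided field close to $B$ with the same flux measure; see~\cite{Treschev} and~\cite[Section~3]{EP}. (This is a statement about the closed two-form $i_B\vol$, so the shape of $\Om$ plays no role.) By Theorem~\ref{T.BT} and Proposition~\ref{P.dense}, there is therefore a field $B_*$ arbitrarily close to $B$ whose Poincar\'e map $G$ has an Anosov island $U$ with no analytic area sequences. We claim that $B_*$ is not in the closure of any~$\cZ_m$. This implies that $\cZ_m$ is nowhere dense.

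Suppose otherwise. Proposition~\ref{P.reduction} and Theorem~\ref{T.rigidity} give a tame equilibrium $(\lB,P)$ and an open set $W\subset D$ on which $f=F^q$ is transitive. Let $\mathcal W\subset O$ be the union of the magnetic lines through~$W$, which is an open set. A continuous function on $\mathcal W$ that is invariant under the flow restricts to an $f$-invariant function on~$W$, so it is constant.

Since $\lB\cdot\nabla P=0$, the pressure is constant on~$\mathcal W$. As $\lB$ does not vanish, it follows that $\curl\lB=\alpha\lB$ on $\mathcal W$ for a continuous function~$\alpha$. Then $\Div(\alpha\lB)=0$ in the sense of distributions. Because $\lB$ is $C^1$ and divergence-free, this means that $\alpha$ is invariant under the flow, and so $\alpha$ is constant too. Hence $\Delta\lB+\alpha^2\lB=0$, and $\lB$ is analytic in~$\mathcal W$.

Now take the pairs given by Proposition~\ref{P.homoclinic}. The magnetic lines through $\bar p$ and $\bar z$ lie in~$\mathcal W$. Project a neighborhood of $\bar p$ along the flow onto a planar disk transverse to $\lB$ at~$\bar p$. This preserves the flux, and on the planar disk the return map, the flux form and the arcs $J^u,J^s$ are analytic. By Proposition~\ref{P.analytic}, the area sequence of $(\bar p,\bar z)$ is analytic. So is that of $(p,z)$, contrary to the choice of~$G$.
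\end{proof}

\section{Poincar\'e maps of tame equilibria: proof of Proposition~\ref{P.reduction}}\label{S.tame}

We begin with two observations.

First, if $B$ and $X_\#B$ are both braided, their Poincar\'e maps are conjugate by a flux-preserving diffeomorphism of~$\DD$. Indeed, in the universal cover of the domain each magnetic line meets a fixed lift of $\DD$ exactly once. This identifies $\DD$ with the space of lines, on which the Poincar\'e map is induced by the deck transformation $\theta\mapsto\theta-2\pi$. A lift of $X$ maps oriented lines to oriented lines. It therefore respects the two ends of the cover and intertwines these deck transformations. It also preserves fluxes, which proves the claim.

Second, suppose that braided fields $B_n$ are bounded in $L^2$ and converge to a tame equilibrium locally uniformly on~$O$. By (T2) and the continuous dependence of solutions to ODEs, $\Pi_{B_n}^{\pm1}\to F^{\pm1}$ locally uniformly on~$D$. Since the flux through $\{\theta=\mathrm{const}\}$ does not depend on the constant, the total fluxes of $B_n$ and $\lB$ are
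\begin{equation}\label{E.flux}
\frac1{2\pi}\int_{\Om'}B_n^\theta\,dx\qquad\text{and}\qquad\frac1{2\pi}\int_O\lB^\theta\,dx\,.
\end{equation}
The former tends to the latter, because $S$ is a null set and the fields are uniformly integrable. The flux densities are positive and converge pointwise on~$D$. By Scheff\'e's lemma, the normalized flux measures converge to $\lmu$ in total variation.

\begin{proof}[Proof of Proposition~\ref{P.reduction}]
Take $B^j\in\cZ_m$ with $B^j\to B_*$, and let $(Y_j,S_j,\lB_j,P_j)$ be the corresponding charts and equilibria. Along a subsequence, $Y_j$ converges in $C^2$ to an embedding, with image $\overline{\Om'}$ say, and $S_j$ converges in the Hausdorff distance to a closed set $S\supset\partial\Om'$. Each compact subset of $O:=\Om'\setminus S$ lies in the domain of $\lB_j$ for large~$j$. By (T3) we may assume that $\lB_j\to\lB$ in $C^1_{\mathrm{loc}}(O)$.

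Then $\nabla P_j$ converges locally uniformly, so on each component of $O$ the pressures converge after subtracting constants. Thus $\lB$ solves~\eqref{E.MHS}. The first inequality in (T3) shows that its flow is complete, and the bounds (T1)--(T3) pass to the limit. Hence $\lB$ is tame. As in the second observation, the Poincar\'e maps of $\lB_j$ and their inverses tend to $F^{\pm1}$ locally uniformly on~$D$. By~\eqref{E.flux} and bounded convergence the total fluxes converge, so the flux measures tend to $\lmu$ in total variation.

For each $j$, use the second observation to choose a braided deformation of $B^j$ with the following properties. Its Poincar\'e map $F_j$ and the inverse $F_j^{-1}$ are within $1/j$ of those of $\lB_j$ at the points at distance at least $1/j$ from~$S_j$, and its flux measure is within $1/j$ of that of~$\lB_j$. By the first observation, $F_j$ is conjugate to $\Pi_{B^j}$ by a flux-preserving map. Finally, Moser's lemma~\cite{DM} gives diffeomorphisms of~$\DD$, tending to the identity, which carry the flux measure of $B^j$ to~$\mu$. They conjugate $\Pi_{B^j}$ to maps $G_j\in\diff$ with $G_j\to G$. Composing the two conjugacies yields~$h_j$.
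\end{proof}

We shall also need the following estimates. Set $\rho(x):=\frac14\dist(x,\DD\setminus D)$.

\begin{lemma}\label{L.power}
Let $f=F^q$ be a power of the Poincar\'e map of a tame equilibrium. The density of $\lmu$ on $D$ is bounded above and below by positive constants, and $\log\rho\in L^1(\lmu)$. Furthermore, there are $b>1$ and $\beta\in(0,1)$ such that, for all $x\in D$,
\[
\rho(f^{\pm1}x)\geq\rho(x)^b\,,\qquad \|f^{\pm1}\|_{C^{1,\beta}(\{y:\,|y-x|\leq\rho(x)^b\})}\leq\rho(x)^{-b}\,.
\]
\end{lemma}

\begin{proof}
The bounds on the density follow from (T2). Let us check that $\rho$ and $d$ are comparable on~$D$. Clearly $d\leq C\rho$. Conversely, let $d(x)$ be small and let $s\in S$ be a point nearest to~$x$. Since $O$ is dense, there are points $s_j\in O$ tending to~$s$. By (T3), $d(\phi^ts_j)\leq(m\,d(s_j))^{1/m}\to0$ for $|t|\leq1$. By (T2), a subsequence of these arcs converges to a Lipschitz curve in $S$ through~$s$, along which $\theta$ increases at rate at least~$1/m$. This curve meets $\{\theta=0\}$ within distance $Cd(x)$ of~$x$, so $\rho\leq Cd$.

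Next, $F(x)=\phi^{\tau(x)}x$, where the return time $\tau$ is bounded above and below and is determined by the implicit function theorem, with $\lB^\theta\geq1/m$. Applying (T3) a bounded number of times gives the estimates for~$f^{\pm1}$. Constants are absorbed by increasing~$b$, as $\rho\leq\frac14$.

Lastly, flow the set $\{x\in D:d(x)<r\}$ for a fixed short time. The resulting tube has volume proportional to the flux of this set, and it is contained in $\{d<(mr)^{1/m}\}$. By (T1), $\lmu\{\rho<r\}\leq Cr^{1/m^2}$, so $\log\rho$ is integrable.
\end{proof}

\section{Rigidity of Anosov islands: proof of Theorem~\ref{T.rigidity}}\label{S.rigidity}

Throughout this section we write $g_n:=G_n^q$ and $f_n:=F_n^q$.

\subsection{The geometry of the island}

The lift of $\hat g$ to $\RR^2$ is the sum of $A$ and a periodic map with Lipschitz constant less than~$\ep_0$. For small $\ep_0$, it preserves the usual cone fields around the eigendirections of~$A$. The contraction argument that proves the structural stability of~$A$ only uses Lipschitz smallness, and it gives an odd homeomorphism conjugating $\hat g$ to~$A$. We refer to the resulting topological coordinates on $U$ as \emph{linear coordinates}.

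A \emph{box} is a compact subset of $U$ which, in linear coordinates, is a small rectangle with sides along the eigendirections. The \emph{unstable extent} of a path in a box is the oscillation of the unstable coordinate along it, and the \emph{stable extent} is defined in the same way. We will use the following properties.

\begin{enumerate}
\item[(I1)] The periodic points of $g$ in $U$ are hyperbolic, and their stable and unstable manifolds lie in $U$ and meet transversally. There is a fixed point $\delta\in U$, with positive eigenvalues, each of whose four branches contains a homoclinic point.
\item[(I2)] Stable and unstable segments in a box have $\mu$-measure zero.
\item[(I3)] If $C$ is compact and connected, $t\geq0$, and both $C$ and $g^t(C)$ lie in a box~$Q$, then $\mu(C)\leq c_Q2^{-t}$.
\end{enumerate}

Property (I1) follows from the cone condition, since $A$ has sixteen fixed points and its half-leaves are dense. For (I2), note that $\mu$ lifts to a finite non-atomic invariant measure on~$\TT^2$, and that a segment has iterates of arbitrarily small diameter. For (I3), lift $C$ to $\RR^2$ in the smooth coordinates, where $\hat g$ acts. Two points on the same unstable eigenline of $A$ are moved apart by $\hat g^t$ by a factor of at least~$2^t$. So each such line meets the lift of $C$ in a set of diameter $O(2^{-t})$, and Fubini's theorem applies.

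\subsection{Crossing paths}

Fix compact arcs $\gamma^u\subset W^u(\delta)$ and $\gamma^s\subset W^s(\delta)$, both containing $\delta$ and a homoclinic point $z_0$ in their interiors. They meet at finitely many points. Let $\ell$ be the loop that goes from $\delta$ to $z_0$ along $\gamma^u$ and returns along~$\gamma^s$. Its winding number takes different values on two small closed disks $\Delta_0,\Delta_1\subset U\setminus(\gamma^u\cup\gamma^s)$, placed on either side of a point of $\ell\setminus\gamma^u$. Set $\kappa:=\min_i\mu(\Delta_i)$.

Choose thin open tubular neighborhoods of $\gamma^u$ and $\gamma^s$ that are disjoint from these disks, and small open disks around the endpoints of the arcs. A \emph{$u$-path} is a path in the tube around $\gamma^u$ that joins its two end disks, and an \emph{$s$-path} is defined likewise. Both conditions are open in the uniform topology.

\begin{lemma}\label{L.cross}
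Every $u$-path meets every $s$-path, and their union separates $\Delta_0$ from~$\Delta_1$.
\end{lemma}

\begin{proof}
Near each of $\delta$ and $z_0$ the tubes overlap in a small square, which the two paths cross between different pairs of opposite sides. So the paths meet in both squares. The subpaths between two such meeting points form a loop homotopic to $\ell$ in the union of the tubes. This loop has different winding numbers around $\Delta_0$ and~$\Delta_1$.
\end{proof}

\begin{lemma}\label{L.stretch}
Given a box $Q$ and $\eta>0$, there is $t_0$ such that the following holds for each $t\geq t_0$ and all $n\geq n_0(t)$. If a path $c$ in $Q$ has unstable extent at least~$\eta$, then $g_n^t(c)$ contains a $u$-path. If it has stable extent at least~$\eta$, then $g_n^{-t}(c)$ contains an $s$-path.
\end{lemma}

\begin{proof}
In linear coordinates, take a thin closed rectangle with central segment~$\gamma^u$, contained in the tube, whose short sides lie in the end disks. The linear flow in the unstable direction is minimal, so every long enough unstable segment runs through the middle half of this rectangle from end to end. Let $\Lambda>1$ be the unstable eigenvalue of~$A$. The path $A^tc$ stays within $O(\Lambda^{-t})$ of an unstable line and travels a distance of at least $\eta\Lambda^t$ along it. Hence, for $t\geq t_0$, some subpath crosses the rectangle from end to end. For fixed $t$ we have $g_n^t\to g^t$ uniformly, which gives the first assertion. The second is symmetric.
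\end{proof}

The next lemma is the only place where we need information on arbitrarily high iterates of~$g_n$. It is a variant of the classical principle that the branches of a conservative saddle have the same closure~\cite{Mather}.

\begin{lemma}\label{L.both}
For all large $n$ the following holds. If an open set $V$ contains a $u$-path, then some $g_n$-iterate of $V$ contains an $s$-path, and vice versa.
\end{lemma}

\begin{proof}
Let $\delta_n$ be the continuation of $\delta$, with invariant manifolds $W^s_n$ and $W^u_n$. For large~$n$, each branch contains a homoclinic point and the continuation of $\gamma^s$ is an $s$-path. By Lemma~\ref{L.cross}, $V$ contains a point $y\in W^s_n$. It suffices to show that $V$ meets~$W^u_n$, for then the $\lambda$-lemma shows that some backward iterate of $V$ contains an $s$-path.

Suppose that $V$ is disjoint from $W^u_n$, and hence from its closure. Let $E$ be the component of $\operatorname{int}\DD\setminus\overline{W^u_n}$ that contains~$y$. It is periodic, since $g_n$ preserves~$\mu$. Consider a loop $\ell'$ that goes along $W^s_n$ from $\delta_n$ to a homoclinic point beyond~$y$, and returns along~$W^u_n$. Its winding number jumps at~$y$, so it takes two different constant values on disks $E_0,E_1\subset E$. Choose a compact connected set $C\subset E$ with $\mu(E\setminus C)<\min_i\mu(E_i)$.

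Let $t$ be a large multiple of the period of~$E$. The loop $g_n^t(\ell')$ misses~$C$, because its unstable part lies in $W^u_n$ and its stable part shrinks to~$\delta_n$. So its winding number is constant on~$C$. But $C$ meets both $g_n^t(E_0)$ and $g_n^t(E_1)$, where the winding numbers differ. The converse statement is symmetric.
\end{proof}

\subsection{Proof of the theorem}\hfill

\smallskip
\noindent\emph{Step 1: Choice of the integers $t_n$.} Fix a box $Q$ and a smaller box $Q'$ in its interior. Choose finitely many open round disks $V_i$, whose closed concentric doubles $2V_i$ lie in~$D$, such that
\[
\lmu(2V_i)<\kappa\,,\qquad \lmu\Big(\bigcup_iV_i\Big)>1-\mu(Q')\,.
\]
For large $n$ the same inequalities hold for $h_n^*\mu$, and $\mu(h_n(V_i))\geq a_0$ for some fixed $a_0>0$. Define
\[
T^u_n:=\{t\in\ZZ: g_n^th_n(V_i)\text{ contains a $u$-path for some }i\}\,,
\]
and define $T^s_n$ likewise with $s$-paths.

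There is $\eta>0$ such that every path-connected set of measure at least $a_0$ that meets $Q'$ contains a path in $Q$ with one of its extents at least~$\eta$. Indeed, either the set joins $Q'$ to $\partial Q$, or it is contained in $Q$ and its measure bounds its diameter from below. Since $g_n$ preserves~$\mu$, for \emph{every} $t\in\ZZ$ one of the sets $g_n^th_n(V_i)$ meets~$Q'$. By Lemma~\ref{L.stretch}, for large~$n$,
\[
(T^u_n-t_0)\cup(T^s_n+t_0)=\ZZ\,.
\]
By Lemma~\ref{L.both}, both sets are nonempty. Hence there are $t_n\in T^u_n$ and $t_n'\in T^s_n$ with $|t_n-t_n'|\leq2t_0+1$. Replace $h_n$ by $g_n^{t_n}h_n$ and pass to a subsequence. We obtain a fixed integer $j$ and two fixed disks $V^u,V^s$ among the $V_i$ such that, for all~$n$,
\begin{equation}\label{E.anchors}
h_n(V^u)\text{ contains a $u$-path}\,,\qquad g_n^jh_n(V^s)\text{ contains an $s$-path}\,.
\end{equation}

\smallskip
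\noindent\emph{Step 2: Equicontinuity.} Let $c_n$ be paths that shrink to a point $x\in D$, and suppose that the paths $h_n(c_n)$ lie in a fixed box. We claim that both extents of $h_n(c_n)$ tend to zero.

Suppose that the unstable extent is bounded below along a subsequence. By Lemma~\ref{L.stretch}, there is a fixed $t$ such that
\[
g_n^th_n(c_n)=g_n^jh_n\big(f_n^{t-j}(c_n)\big)
\]
contains a $u$-path for large~$n$ in the subsequence. By~\eqref{E.anchors} and Lemma~\ref{L.cross}, the path $f_n^{t-j}(c_n)$ meets~$V^s$. It shrinks to the point $f^{t-j}(x)$, so it is eventually contained in~$2V^s$. Therefore the set $g_n^jh_n(2V^s)$ contains both a $u$-path and an $s$-path. Its complement in $\DD$ is connected, and meets both $\Delta_0$ and $\Delta_1$ because the set has measure less than~$\kappa$. This contradicts Lemma~\ref{L.cross}. The stable extent is handled in the same way, using~$V^u$.

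\smallskip
\noindent\emph{Step 3: The semiconjugacy.} Pass to a subsequence along which the graphs of $h_n$ converge, in the Hausdorff distance, to a closed set $\Gamma\subset\DD\times\DD$. Its fibers $\Gamma(x):=\{y:(x,y)\in\Gamma\}$ are nonempty. Set
\[
W:=\{x\in D:\Gamma(x)\cap U\neq\emptyset\}\,.
\]
This set is nonempty: if $C\subset D$ is compact and $\lmu(C)>1-\mu(Q')$, then $h_n(C)$ meets $Q'$ for all large~$n$.

Let $x\in W$, $y\in\Gamma(x)\cap U$ and $y'\in\Gamma(x)$. There are sequences $x_n,x_n'\to x$ with $h_n(x_n)\to y$ and $h_n(x_n')\to y'$. If $y'\neq y$, the image under $h_n$ of the segment $[x_n,x_n']$ leaves a small box centered at~$y$, and its initial part contradicts Step~2. So $\Gamma(x)$ is a single point $h(x)\in U$. As $\Gamma$ is closed, it follows that $W$ is open and that $h_n\to h$ locally uniformly on~$W$.

Passing to the limit in $h_nf_n^{\pm1}=g_n^{\pm1}h_n$ gives $f(W)=W$ and $h\circ f=g\circ h$. If $V\subset W$ is compact, every neighborhood of $h(V)$ contains $h_n(V)$ for large~$n$. Thus $\mu(h(V))\geq\lim\mu(h_n(V))=\lmu(V)$.

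\smallskip
\noindent\emph{Step 4: Transitivity.} Let $V,V'\subset W$ be closed disks, so small that $h(V)$ and $h(V')$ lie in the interiors of boxes. These images have positive measure. By (I2), there are paths $c\subset V$ and $c'\subset V'$ such that $h(c)$ has positive unstable extent and $h(c')$ has positive stable extent. The same holds for $h_n(c)$ and $h_n(c')$, uniformly for large~$n$. By Lemmas~\ref{L.cross} and~\ref{L.stretch}, there is a fixed $t$ such that $g_n^th_n(V)$ meets $g_n^{-t}h_n(V')$ for all large~$n$. That is, $f_n^{2t}(V)$ meets~$V'$. Letting $n\to\infty$, we find that $f^{2t}(V)$ meets~$V'$. This completes the proof of Theorem~\ref{T.rigidity}.

\section{Homoclinic orbits of the limit: proof of Proposition~\ref{P.homoclinic}}\label{S.homoclinic}

The map $h$ need not be proper, so a given periodic orbit of the island may be lost in the singular set. We therefore find a homoclinic orbit of $f$ directly, by means of Pesin theory.

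\subsection{Existence of a homoclinic orbit}

By Lemma~\ref{L.power}, Oseledets' theorem applies to $(f,\lmu)$. The determinants of the matrices $Df^t$ are bounded above and below, so the two Lyapunov exponents are opposite.

\begin{lemma}\label{L.exponents}
The Lyapunov exponents of $f$ are nonzero almost everywhere in~$W$.
\end{lemma}

\begin{proof}
Suppose not. By the theorems of Oseledets, Birkhoff and Poincar\'e, there is a recurrent point $x\in W$ such that $\log\|Df^t(x)^{\pm1}\|$ and $\log\rho(f^tx)$ are $o(t)$ as $t\to\infty$. Fix $L>(b+3)/\beta$, and then $\ep>0$ with $2L\ep<\log2$. For large $T$,
\[
\|Df^t(x)^{\pm1}\|\leq e^{\ep T}\,,\qquad\rho(f^tx)\geq e^{-\ep T}\qquad\text{for }0\leq t\leq T\,.
\]
Let $V$ be the closed disk of center $x$ and radius $r:=e^{-L\ep T}$. For $y\in V$, set $w_t:=Df^t(x)^{-1}(f^ty-f^tx)$. As long as $|w_t|\leq2r$ and $t<T$, we have $|f^ty-f^tx|\leq2re^{\ep T}\leq\rho(f^tx)^b$. Lemma~\ref{L.power} then gives
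\[
|w_{t+1}-w_t|\leq e^{(1+b)\ep T}(2re^{\ep T})^{1+\beta}\leq r/T
\]
if $T$ is large. By induction, $f^T(V)$ lies within $2re^{\ep T}$ of~$f^Tx$.

Now let $T\to\infty$ along times for which $f^Tx\to x$. Then $h(V)$ and $g^Th(V)=h(f^TV)$ eventually lie in a fixed box around~$h(x)$. By Theorem~\ref{T.rigidity} and (I3),
\[
c\,e^{-2L\ep T}\leq\lmu(V)\leq\mu(h(V))\leq C\,2^{-T}\,,
\]
which is false for large~$T$.
\end{proof}

We use two results from the literature. The first is due to Lima and Matheus~\cite[Theorem~1.3 and the remarks following it]{LM}. It applies to surface diffeomorphisms defined off a closed set and satisfying power bounds as in Lemma~\ref{L.power}. (Their uniform H\"older constant is obtained by shrinking the radii and halving~$\beta$.) Let $\nu$ be an ergodic hyperbolic measure with $\log\rho\in L^1(\nu)$. Then there are a countable-state topological Markov shift $\sigma$ and a continuous map $\pi$ from it to~$D$ such that $\pi\circ\sigma=f\circ\pi$ and $\nu$ lifts to an ergodic measure~$\hat\nu$. Moreover, $\pi$ preserves the entropy of every invariant probability measure.

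The second is Katok's theorem~\cite[Theorem~4.3]{Katok}. For a $C^{1,\beta}$ surface diffeomorphism, the support of an ergodic measure of positive entropy lies in the closure of the hyperbolic periodic points that have a transverse homoclinic point. The proof takes place in a neighborhood of the support, so it applies to measures with compact support in~$D$.

Hyperbolic periodic points form a countable set. By Lemmas~\ref{L.power} and~\ref{L.exponents}, we can therefore choose an ergodic component $\nu$ of $\lmu|_W$ that is hyperbolic and non-atomic and has $\log\rho\in L^1(\nu)$. Its lift $\hat\nu$ is carried by an irreducible component of the shift, which is not a single cycle. The set $\pi^{-1}(W)$ is open and has full measure, so it contains a cylinder of positive measure. Take a finite strongly connected subgraph that contains the word defining this cylinder and is not a cycle. The measure of maximal entropy of the corresponding subshift has full support in it. It projects to an ergodic measure of positive entropy, whose support is compact in $D$ and meets~$W$.

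By Katok's theorem, some power $f^N$ has a homoclinic pair $(\bar p,\bar z)$ with $\bar p\in W$. The invariant manifolds of $\bar p$ lie in~$W$, since $W$ is open and invariant.

\subsection{Equality of the areas}

Set $p:=h(\bar p)$ and $z:=h(\bar z)$. By (I1), $p$ is a hyperbolic fixed point of~$g^N$. Doubling $N$, we may assume that its eigenvalues are positive. Given a small neighborhood $\cN$ of~$p$, choose a neighborhood $\bar\cN\subset W$ of $\bar p$ with $h(\bar\cN)\subset\cN$. Orbits that stay in $\bar\cN$ are sent to orbits that stay in~$\cN$, so $h$ maps the local invariant manifolds of $\bar p$ into those of~$p$. By iteration, $h$ maps $W^s(\bar p)$ to $W^s(p)$ and $W^u(\bar p)$ to $W^u(p)$, continuously for the intrinsic topologies of these curves.

Let $\bar c_k$ and $\bar R_k$ be the points and rectangles of the pair $(\bar p,\bar z)$. The loop $h(\partial\bar R_k)$ lies in a finite union of compact arcs of $W^s(p)$ and $W^u(p)$, which is a null set. The Jordan curves $h_n(\partial\bar R_k)$ converge uniformly to this loop. Hence, off that null set, the indicator functions of $h_n(\bar R_k)$ converge pointwise to $|\omega_k|$, where $\omega_k$ is the winding number of the loop. Therefore
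\begin{equation}\label{E.winding}
\lmu(\bar R_k)=\lim_{n\to\infty}\mu(h_n(\bar R_k))=\int|\omega_k|\,d\mu\,.
\end{equation}

We claim that $z\neq p$. Otherwise $h$ maps the closure of the $f^N$-orbit of $\bar z$ to~$p$. For large $k$ the whole $g^N$-orbit of $h(\bar c_k)$ then stays in~$\cN$, so $h(\bar c_k)=p$ as well. Each side of $\bar R_k$ is thus mapped to a closed loop within an arc. This gives $\omega_k=0$ almost everywhere, contradicting~\eqref{E.winding}.

So $z$ is a homoclinic point of~$p$, and it is transverse by (I1). Use the same integer $i$ for both pairs in~\eqref{E.ck}, and take the arcs for $(\bar p,\bar z)$ so short that $h$ maps them into those for $(p,z)$. Then $h(\bar c_k)$ satisfies~\eqref{E.ck}, so $h(\bar c_k)=c_k$ for large~$k$. Thus $h$ sends the corners of $\bar R_k$ to those of~$R_k$. The image of each side is homotopic, with fixed endpoints and within an arc of the same invariant manifold, to the corresponding side of~$R_k$. Hence $|\omega_k|$ is the indicator function of $R_k$ almost everywhere, and~\eqref{E.winding} gives $\lmu(\bar R_k)=\mu(R_k)$. Proposition~\ref{P.homoclinic} follows.

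\section{Area sequences: proofs of Propositions~\ref{P.analytic} and~\ref{P.dense}}\label{S.areas}

Expansions similar to the one below are used in the study of length spectra of billiards~\cite{DKL}.

\begin{proof}[Proof of Proposition~\ref{P.analytic}]
By Moser's theorem~\cite{Moser}, there are analytic coordinates centered at $p$ in which the area is $dx\,dy$ and
\[
\psi(x,y)=\big(xe^{-\ell(w)},\,ye^{\ell(w)}\big)\,,\qquad w:=xy\,,
\]
with $\ell$ analytic and $\ell(0)>0$. Increasing $i$ and reflecting the axes, we may assume that $\psi^iz$ and $\psi^{-i}z$ lie on the positive half-axes. By transversality, $w$ is an analytic parameter on $J^u$ and on~$J^s$. These arcs are then given by $x=\xi(w)$ and $y=\eta(w)$, with $\xi,\eta$ positive and analytic.

In the coordinates $(w,\log y)$ the area is $dw\,d\log y$, and $\psi$ is the translation of $\log y$ by~$\ell(w)$. So the slice of $R_k$ at a fixed $w>0$ has length
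\[
\chi(w)-2k\ell(w)-\log w\,,\qquad \chi:=\log(\xi\eta)+2i\ell\,,
\]
and $w$ ranges up to the first zero $w_k$ of this expression.

Write $\ell(w)=\ell(0)+w\ell_1(w)$, $\lambda:=e^{-2\ell(0)}$, $u:=\lambda^k$ and $v:=k\lambda^k$. With $w=u\Psi$, the equation for a zero becomes
\[
\Psi=\exp\big(\chi(u\Psi)-2v\Psi\,\ell_1(u\Psi)\big)\,.
\]
By the implicit function theorem, it has a holomorphic solution $\Psi(u,v)$ near the origin. The length is decreasing on $(0,u\Psi]$ because $ku\to0$, so $w_k=u\Psi(u,v)$ for large~$k$. Integrating by parts,
\[
a_k=w_k-\int_0^{w_k}w\chi'(w)\,dw+2k\int_0^{w_k}w\ell'(w)\,dw\,.
\]
The last term is the product of $kw_k=v\Psi$ and an analytic function of~$w_k$. So $a_k$ is a holomorphic function of $(u,v)$.
\end{proof}

For each integer $M\geq2$, choose $k_M\geq M$, increasing with~$M$, such that $k(1-1/M)^k\leq1/(2M)$ for $k\geq k_M$. Let $\cS_M$ be the set of sequences $(\Phi(\lambda^k,k\lambda^k))_{k\geq k_M}$, where $\lambda\in[1/M,1-1/M]$ and $\Phi$ is holomorphic and bounded by $M$ on the bidisk of radius~$1/M$. By Montel's theorem, $\cS_M$ is closed under pointwise limits. Every analytic sequence has its tail in $\cS_M$ for all large~$M$.

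\begin{lemma}\label{L.unique}
Two sequences in $\cS_M$ that agree for all large $k$ are equal.
\end{lemma}

\begin{proof}
Each sequence is the sum of an absolutely convergent series $\sum_jP_j(k)\lambda^{jk}$, with $P_j$ a polynomial of degree at most~$j$. The terms with $j\geq J$ contribute $O(k^J\lambda^{Jk})$. The difference of two such sequences is thus a series $\sum_\nu Q_\nu(k)\nu^k$, with polynomial coefficients and bases $\nu\in(0,1]$ accumulating only at~$0$. If some $Q_\nu$ is nonzero, the term with the largest such $\nu$ dominates, and the difference is nonzero for all large~$k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.dense}]
Let $\cY$ be the set of maps $G'\in\diff$ that agree with $G$ outside $U$ and for which $U$ is an Anosov island with the same chart. We give it the sum of a complete $C^\infty$ distance and $\sup\|D\hat g'-D\hat g''\|$. It is open in the complete metric space defined by allowing $\sup\|D\hat g'-A\|\leq\ep_0$, so it is a Baire space. For $H\in C_c^\infty(U)$, let $\varphi_H^\ep$ be the Hamiltonian flow of~$H$. If $G'\in\cY$, then $G'\circ\varphi^\ep_H$ lies in $\cY$ for small $\ep$ and tends to $G'$ as $\ep\to0$. This perturbation replaces $g':=(G')^q$ on $U$ by $g'\circ\varphi_H^\ep$.

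A homoclinic pair of $(g')^N$, together with its points $c_k$ for $k$ larger than some~$k_0$, has a continuation to a neighborhood of $G'$ in~$\diff$, on which each $a_k$ is continuous. The space $\diff$ has a countable basis of connected open sets. A continuation over such a set is determined by its value at one map, and each map has countably many homoclinic pairs. So countably many continuations account for all the pairs. Fix one of them, and an integer $M$ with $k_M>k_0$. In the open subset of $\cY$ where this continuation is defined and lies in~$U$, the condition $(a_k)_{k\geq k_M}\in\cS_M$ is closed. By Baire's theorem, it suffices to show that it can be destroyed by an arbitrarily small perturbation.

Let $G'$ satisfy this condition and set $\psi:=(g')^N$. Take a primitive $\vartheta$ of the area form on~$\DD$, and write $\psi^*\vartheta-\vartheta=dL$. For a homoclinic point $c$ of~$p$, let $\mathcal A(c)$ be the integral of $\vartheta$ over the loop that goes from $p$ to $c$ along $W^u(p)$ and returns along $W^s(p)$. Iterating each arc until it shrinks to $p$ and telescoping, we get
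\begin{equation}\label{E.action}
\mathcal A(c)=\sum_{t\in\ZZ}\big[L(\psi^tc)-L(p)\big]\,.
\end{equation}
In particular, $\mathcal A$ is constant on orbits. Stokes' theorem on $R_k$ gives
\begin{equation}\label{E.ak}
a_k=|\mathcal A(c_k)-2\mathcal A(z)|\,.
\end{equation}

Let $K$ be the union of the $g'$-orbits of $p$, $z$ and all the points~$c_j$. This set is compact, and it accumulates only on the orbits of $p$ and~$z$. For large~$k$, the point $c_k$ is close to $p$ and off its local invariant manifolds, so it lies on neither of these two orbits. Fix such a $k\geq k_M$. Then $c_k$ is isolated in~$K$, and it lies on the orbit of $c_j$ for only finitely many~$j$.

Choose $H\in C^\infty_c(U)$ equal to $1$ near $c_k$ and to $0$ near $K\setminus\{c_k\}$. The flow $\varphi_H^\ep$ is the identity near~$K$. So the points $p,z,c_j$ keep their orbits under the perturbation, and they are their own continuations. On the other hand, the form $(\varphi_H^\ep)^*\vartheta-\vartheta$ has a primitive that equals $\pm\ep H$ near~$K$, the sign being fixed by convention. By~\eqref{E.action}, $\mathcal A(z)$ does not change, while $\mathcal A(c_j)$ changes by $\pm\ep$ if the $g'$-orbit of $c_j$ contains $c_k$, and does not change otherwise. By~\eqref{E.ak}, for small $\ep\neq0$ the perturbation changes $a_k$ and only finitely many other terms. By Lemma~\ref{L.unique}, the new sequence is not in~$\cS_M$.
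\end{proof}

\appendix

\section{Relaxation models: proof of Corollary~\ref{C.dyn}}\label{A.dyn}

In both models, the field obeys $\partial_tB=\curl(v\times B)$ with $v$ divergence-free and tangent to $\partial\Om$. Hence $B(t)=(X^t)_\#B_0$, where $X^t$ is the flow of~$v$. In viscous non-resistive MHD, the velocity solves
\[
\partial_tv+v\cdot\nabla v=\nu\Delta v+B\cdot\nabla B-\nabla p\,,\qquad v|_{\partial\Om}=0\,,
\]
with $\nu>0$. In Moffatt's equations~\cite{Moffatt21,BFV} one takes $v=\mathbb A^{-\gamma}\,\mathbb P(B\cdot\nabla B)$, where $\gamma\geq0$, $\mathbb P$ is the Leray projector and $\mathbb A$ is the Stokes operator. In either case, the energy identity and Poincar\'e's inequality give
\[
\sup_t\|B(t)\|_{L^2}<\infty\,,\qquad\int_0^\infty\|v(t)\|_{L^2}^2\,dt<\infty\,.
\]

Suppose that $\inf B^\theta>0$ and that $\curl B(t)$ is bounded in $C^\beta$. By the div-curl estimate, $B(t)$ is bounded in $C^{1,\beta}(\BOm)$. It follows that $\partial_tB$ tends to zero in $L^2(n,n+1;H^{-1})$ as $n\to\infty$. So, along a subsequence, $B(n+s)$ converges in~$C^1$, uniformly for $s\in[0,1]$, to a time-independent field $\lB\in C^{1,\beta}(\BOm)$.

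In the first model, test the equation for $v$ against $\zeta(t-n)w(x)$, where $\zeta\in C_c^\infty(0,1)$ and $w\in C^\infty_c(\Om,\RR^3)$ is divergence-free. In the second, test against the same product with $w$ an eigenfield of~$\mathbb A$. All the terms containing $v$ tend to zero, so $\mathbb P(\lB\cdot\nabla\lB)=0$. Thus $\lB$ solves~\eqref{E.MHS}. It is tangent to the boundary and satisfies $\lB^\theta>0$ on~$\BOm$, so it is a tame equilibrium with $S=\partial\Om$. The field $B_0$ relaxes to it, which contradicts Theorem~\ref{T.main}.

\end{document}
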